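\documentclass{amsproc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\RN}{\mathrm{N}}
\newcommand{\RT}{\mathrm{T}}
\newcommand{\tr}{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Cubic Moment on Compact Hyperbolic 3-Manifolds]{Cubic Moment and Uniform Quantum Unique Ergodicity on Compact Arithmetic Hyperbolic 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that the cubic moment of a Hecke--Maass form $\phi$ on a compact congruence hyperbolic 3-manifold tends to zero as its eigenvalue $1+t^2$ grows, as predicted by the random wave conjecture. More generally, the projection of $\phi^2-1$ to the spectral window $[U,U+1]$ tends to zero in $L^2$, uniformly for $U\leqslant(2-\eta)t$. The results are unconditional. The idea is to pass to the frame bundle, where such a projection is controlled by the mass in tubes around geodesics. Thin tubes are treated by amplification and thick tubes by arithmetic quantum unique ergodicity.
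\end{abstract}

\maketitle

\section{Introduction}

\subsection{Random Wave Conjecture and Cubic Moment}

Let $M$ be a hyperbolic manifold of finite volume, with its measure normalized to have mass one. Let $\phi$ be a real Laplace eigenfunction with $\|\phi\|_2=1$ and spectral parameter $t$. The random wave model of Berry \cite{Berry} (see also \cite{HR}) predicts that the values of $\phi$ become Gaussian as $t\to\infty$. The first prediction for the moments that does not follow from the normalization is
\begin{equation}\label{1eq: cubic}
\int_M\phi^3\longrightarrow0 .
\end{equation}

In 2002, Watson \cite{Watson} proved \eqref{1eq: cubic} for Hecke--Maass forms on the modular surface, with the bound $O(t^{-1/6+\varepsilon})$, by his triple product formula. See \cite{Huang,WZ} for later work on cubic moments on surfaces. Arithmetic quantum unique ergodicity (AQUE) for surfaces is due to Lindenstrauss \cite{Lindenstrauss} and Soundararajan \cite{Sound}. It states that
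\begin{equation}\label{1eq: QUE}
\int_M\phi^2\psi\longrightarrow0
\end{equation}
for each \emph{fixed} test function $\psi$ of mean zero.

Now let $M$ be a compact congruence hyperbolic 3-manifold. Here the Gaussian prediction can fail for high moments: in 1994, Rudnick and Sarnak \cite{RS} found eigenfunctions that take values of size $t^{1/2}$, and these have unbounded eighth moment. AQUE was proved in this setting in 2022 by Shem-Tov and Silberman \cite{STS}.

For the cubic moment, the $L^3$ bound of Sogge \cite{Sogge} gives $O(t^{1/2})$. In 2024, Hou \cite{Hou} obtained a small power saving over Sogge's bounds for $2<p<4$ by amplification.

Watson's argument does not reach \eqref{1eq: cubic} in dimension three. By the formula of Ichino \cite{Ichino} (see Marshall \cite{Marshall1} for the complex place), up to local factors and $t^{\pm\varepsilon}$, the square of the cubic moment is
\[
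t^{-3}L(1/2,\phi\times\phi\times\phi)=t^{-3}L(1/2,\mathrm{Sym}^3\phi)\,L(1/2,\phi)^2 .
\]
The conductor is $t^{16}$, so \eqref{1eq: cubic} asks for slightly more than the Burgess exponent $3/16$. This is well beyond the general subconvex bound of Hu, Michel, and Nelson \cite{HMN}. A Weyl bound for $L(1/2,\phi)$, together with convexity for the symmetric cube, gives only $\int\phi^3\ll t^{1/6+\varepsilon}$. To our knowledge, even the boundedness of the cubic moment was not known for compact $M$.

In this paper, we prove \eqref{1eq: cubic} for these manifolds. It follows from a form of \eqref{1eq: QUE} in which $\psi$ is allowed to vary with $\phi$.

\subsection{Main Results}

Let $\mathrm F\subset\C$ be a number field with exactly one complex place, given by this embedding, and let $\mathfrak o$ be its ring of integers. Let $\mathrm D\subset\mathrm M_2(\C)$ be a quaternion division algebra over $\mathrm F$ that is ramified at every real place. Let $\mathcal O\subset\mathrm D$ be a maximal order, and let $\mathfrak q\subset\mathfrak o$ be a non-zero ideal divisible by the ramified primes of $\mathrm D$. Put
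\[
\varGamma=\{\gamma\in\mathcal O:\det\gamma=1,\ \gamma\equiv1\ (\mathrm{mod}\,\mathfrak q\mathcal O)\},\qquad M=\varGamma\backslash\mathbb H^3 .
\]
Every compact congruence hyperbolic 3-orbifold is finitely covered by such an $M$.

A Hecke--Maass form is a real Laplace eigenfunction on $M$ of norm one that is also a Hecke eigenfunction (see \S\ref{sec: Hecke}). We write its eigenvalue as $1+t^2$. Let $\{\psi_j\}$ be a real orthonormal basis of Laplace eigenfunctions, with eigenvalues $1+t_j^2$, $t_j\geqslant0$. For the finitely many eigenvalues below $1$, we set $t_j=0$. Let $\Pi_U$ be the orthogonal projection onto the span of the $\psi_j$ with $U\leqslant t_j\leqslant U+1$.

\begin{thm}\label{thm: window}
Fix $0<\eta<1$. Let $\phi_1,\phi_2$ be Hecke--Maass forms on $M$ whose parameters $t_1,t_2\geqslant0$ satisfy
\begin{equation}\label{1eq: triangle}
|t_1-t_2|\leqslant(1-\eta)U,\qquad U\leqslant(1-\eta)(t_1+t_2).
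\end{equation}
Then, uniformly in $\phi_1$ and $\phi_2$,
\begin{equation}
\|\Pi_U(\phi_1\phi_2)\|_2^2=\sum_{U\leqslant t_j\leqslant U+1}\bigg|\int_M\phi_1\phi_2\psi_j\bigg|^2\longrightarrow0,\qquad(U\to\infty).
\end{equation}
\end{thm}

Note that $U$ may grow arbitrarily slowly in terms of $t_1$ and $t_2$. Hence AQUE is uniform in the test eigenfunction, up to and including the frequency of $\phi$ itself.

\begin{thm}\label{thm: QUE}
Fix $0<\eta<1$. For Hecke--Maass forms $\phi$ on $M$, we have
\begin{equation}
\sup_{0\leqslant U\leqslant(2-\eta)t}\|\Pi_U(\phi^2-1)\|_2\longrightarrow0,\qquad(t\to\infty).
\end{equation}
\end{thm}

\begin{thm}\label{thm: cubic}
For Hecke--Maass forms $\phi$ on $M$, we have
\begin{equation}
\int_M\phi^3\longrightarrow0,\qquad(t\to\infty).
\end{equation}
\end{thm}

\subsection{Bilinear Forms with Oscillatory Kernels}

Let $\e(z)=\exp(i\,\mathrm{Re}\,z)$. For $T\geqslant1$, $\zeta=(p,w)\in\C^2$, and $f\in L^2(\C)$, define
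\[
\rho(\zeta)f(x)=\e\big(Tw(x-p/2)\big)f(x-p),\qquad \mathrm d^*\zeta=(T/2\pi)^2\dd p\dd w .
\]
Let $\theta_T(x)=(T/\pi)^{1/2}\exp(-T|x|^2/2)$. The Husimi measure of $f$ is
\[
\mathrm d\mu_f(\zeta)=|\langle f,\rho(\zeta)\theta_T\rangle|^2\,\mathrm d^*\zeta ,
\]
and its total mass is $\|f\|_2^2$. Let $m_f(\sigma)$ be the supremum of the $\mu_f$-measures of the balls of radius $\sigma$ in $\C^2$.

Let $\mathcal D\subset\C^2$ be an open bidisc, and let $b\in C_c^\infty(\mathcal D)$ be real. Let $U\geqslant1$, and assume that $\delta=U/T\ll1$. Let $\Phi_0(p)$ and $\Phi_1(p,q)$ be holomorphic on $\mathcal D$, with each derivative bounded. Assume that, for a constant $c\neq0$,
\begin{equation}\label{1eq: nondegenerate}
\big|\partial_p\partial_q(\partial_q-\delta\partial_p)\Phi_1-c\big|\leqslant|c|/2\qquad\text{on }\mathcal D .
\end{equation}
For $f_1,f_2\in C_c^\infty(\C)$, define
\begin{equation}\label{1eq: B}
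\mathscr B(q)=\int_\C f_1(p)f_2(-p-\delta q)\,b(p,q)\,\e\big(-T\Phi_0(p)-U\Phi_1(p,q)\big)\dd p .
\end{equation}

\begin{prop}\label{prop: bilinear}
Let $1/U\leqslant\kappa\leqslant1$. Suppose that both $f=f_1$ and $f=f_2$ satisfy
\begin{equation}\label{1eq: mass}
\|f\|_2\ll1,\qquad m_f(\sigma)\ll\sigma^4+\kappa\sigma^{9/8}\quad\text{for all }\sigma>0 .
\end{equation}
Then
\begin{equation}
\int_\C|\mathscr B(q)|^2\dd q\ll\frac{\kappa^{1/3}}U .
\end{equation}
The implied constant depends only on $\mathcal D$, $b$, $c$, and the bounds assumed above.
\end{prop}

The proof starts from Cauchy--Schwarz and H\"ormander's theorem, as in the work of Li \cite{Li} and of Niepla, O'Neill, and Zeng \cite{NOZ} on trilinear oscillatory integrals. For bounded $f_1,f_2$, that argument gives $O(1/U)$, which corresponds to $O(1)$ in Theorem \ref{thm: window}. We keep track of frequencies as well as positions. This allows us to replace boundedness by \eqref{1eq: mass} and to gain the factor $\kappa^{1/3}$.

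\subsection{Remarks}

Dimension three is critical for \eqref{1eq: cubic}. On the unit ball of $\mathbb H^3$, the radial eigenfunction $\sin(tr)/\sinh r$ has $L^2$-norm $\asymp1$, while the Riemannian integral of its cube tends to $\pi^2$. Thus some information on the distribution of mass is necessary.

The first step of Proposition \ref{prop: bilinear} is van der Corput's inequality, with a parameter $\varDelta$. Informally, it enlarges the spherical window to a $\varDelta\times\varDelta$ box of representations of $\mathrm{PSL}_2(\C)$, most of them non-spherical. Such an enlargement is used by Qi \cite{Qi} for symmetric square $L$-functions. Here it costs $\varDelta^2$, and equidistribution at scale $1/\varDelta$ saves $\varDelta^3$.

In \eqref{1eq: mass}, it is essential that the exponent $9/8$ exceeds $1$, so positivity of entropy would not be enough. We prove in Lemma \ref{lem: tube} that a tube of radius $\sigma$ has mass $O(\sigma^{4/3-\varepsilon})$.

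We obtain no rate of convergence, because none is given in \cite{STS}. The range in which $U$ is close to $t_1+t_2$ is not treated.

\subsection*{Convention}

The letter $\varepsilon$ denotes a small positive number, not always the same. Implied constants may depend on $M$, $\eta$, $\varepsilon$, and fixed cut-off functions, but never on $\kappa$. Integrals over $\C$ are taken with respect to Lebesgue measure, and $\mathcal S$ is the Schwartz space of $\C$.

\section{Basic Notions}

Let $G=\mathrm{PSL}_2(\C)=\mathrm{PGL}_2(\C)$, regarded as the group of M\"obius transformations. Let $X=\varGamma\backslash G$, with the Haar measure normalized so that $X$ has volume one.

\subsection{Hecke Operators}\label{sec: Hecke}

Let $n\in\mathfrak o$ be non-zero, congruent to $1$ modulo $\mathfrak q$, and positive at the real places. Let $\RN(n)$ be its absolute norm. Define
\[
\mathcal O(n)=\{\gamma\in\mathcal O:\det\gamma=n,\ \gamma\equiv1\ (\mathrm{mod}\,\mathfrak q\mathcal O)\},
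\]
\[
\RT_n\Psi(g)=\frac1{\sqrt{\RN(n)}}\sum_{\gamma\in\varGamma\backslash\mathcal O(n)}\Psi(\gamma g).
\]
These operators on $L^2(X)$ are self-adjoint and commute with right translations. We have $\RT_m\RT_n=\RT_{mn}$ for coprime $m,n$, and, if $\varpi$ generates a prime ideal,
\begin{equation}\label{2eq: Hecke}
\RT_\varpi^2=\RT_{\varpi^2}+1,\qquad \RT_{\varpi^2}^2=\RT_{\varpi^4}+\RT_{\varpi^2}+1 .
\end{equation}
A Hecke eigenfunction is a joint eigenfunction of the $\RT_n$ and of the spherical Hecke algebras of $\mathrm{SL}_2(\mathrm F_v)$ at the finite places $v\nmid\mathfrak q$. The restriction to $X$ of an adelic Hecke eigenform on $\mathrm D^\times/\mathrm F^\times$ of level $\mathfrak q$ is of this kind.

\subsection{Principal Series}

For real $t$, let $\pi_t$ be the unitary representation of $G$ on $L^2(\C)$ given by
\[
\pi_t(h^{-1})v(z)=|h'(z)|^{1+it}v(h(z)).
\]
Its unit spherical vector is $v_t^\circ(z)=\pi^{-1/2}(1+|z|^2)^{-1-it}$, and $\mathcal S$ embeds continuously in its smooth vectors.

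A normalized eigenfunction $\phi$ on $M$ with eigenvalue $1+t^2$ determines an isometry $\iota:L^2(\C)\to L^2(X)$ such that
\[
\iota(v_t^\circ)=\phi,\qquad \iota(\pi_t(h)v)(g)=\iota(v)(gh).
\]
It maps smooth vectors continuously into $C^\infty(X)$. Orthogonal eigenfunctions give orthogonal images. If $\phi$ is a Hecke--Maass form, then every non-zero $\iota(v)$ is a Hecke eigenfunction.

\subsection{Wave Packets}

For $t\geqslant1$ and $B\in L^2(\C)$, set
\[
B^{[t]}(z)=\sqrt t\,B(\sqrt t\,z)\,\e(tz),\qquad \phi_B=\iota\big(B^{[t]}\big),
\]
so that $\|\phi_B\|_2=\|B\|_2$. Let $S\subset G$ be the torus that fixes $0$ and $2$. Its elements are
\[
h(z)=\frac{az}{1+(a-1)z/2},\qquad a\in\C^\times .
\]
Since $h''(0)/h'(0)=1-a$, the function $\omega_h(z)=\log(h'(z)/a)+h(z)-z$ is $O(|z|^2)$ near $0$. Directly from the definitions,
\begin{equation}\label{2eq: torus}
\pi_t(h^{-1})B^{[t]}=|a|^{it}B_h^{[t]},
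\end{equation}
where
\begin{equation}\label{2eq: Bh}
B_h(Z)=\big|h'(Z/\sqrt t)\big|\,B\big(\sqrt t\,h(Z/\sqrt t)\big)\,\e\big(t\,\omega_h(Z/\sqrt t)\big).
\end{equation}

\begin{lem}\label{lem: torus}
{\rm(1)} For fixed $B\in C_c^\infty(\C)$ and $h\in S$, the function $B_h$ converges in $L^2(\C)$ as $t\to\infty$.

{\rm(2)} Given $R>0$, there is a compact neighborhood $S_0$ of $1$ in $S$ with the following property. If $B$ stays in a bounded subset of $\mathcal S$ and $B^{[t]}$ is supported in $|z|\leqslant R$, then $B_h$ stays in a bounded subset of $\mathcal S$, uniformly for $h\in S_0$ and $t\geqslant1$.
\end{lem}

\begin{proof}
In (1), the limit is $|a|B(aZ)\e(\omega_h''(0)Z^2/2)$.

For (2), choose $S_0$ so that each $h\in S_0$ has no pole in $|z|\leqslant3R$ and $h^{-1}$ maps $|z|\leqslant R$ into $|z|\leqslant2R$. Then $B_h$ is supported in $|Z|\leqslant2R\sqrt t$. On this disc, $\sqrt t\,h(Z/\sqrt t)$ has modulus $\asymp|Z|$, and its derivatives of positive order are bounded. The first derivative of $t\omega_h(Z/\sqrt t)$ is $O(|Z|)$, and the higher ones are bounded. The claim follows from \eqref{2eq: Bh}.
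\end{proof}

\section{The Ambiguity Function}

For $f\in\mathcal S$, let $A_f(\zeta)=\langle f,\rho(\zeta)f\rangle$, and put
\[
E_f(\sigma)=\int_{\C^2}|A_f(\zeta)|^2\exp(-|\zeta|^2/\sigma^2)\,\mathrm d^*\zeta .
\]

\begin{lem}\label{lem: energy}
If $f$ satisfies \eqref{1eq: mass}, then for all $\sigma>0$ we have
\[
E_f(\sigma)\ll T^{-2}+\sigma^4+\kappa\sigma^{9/8}.
\]
\end{lem}

\begin{proof}
Write $[\zeta,\zeta']=wp'-w'p$, so that $\rho(\zeta)\rho(\zeta')=\e(T[\zeta,\zeta'])\rho(\zeta')\rho(\zeta)$. Moyal's identity \cite[Chapter 1]{Folland} reads
\[
\int\langle f,\rho(\zeta)k\rangle\overline{\langle f',\rho(\zeta)k'\rangle}\,\mathrm d^*\zeta=\langle f,f'\rangle\overline{\langle k,k'\rangle}.
\]
On taking $f'=\rho(\zeta')f$ and $k'=\rho(\zeta')k$, we get
\begin{equation}\label{3eq: Fourier}
\int|\langle f,\rho(\zeta)k\rangle|^2\e(T[\zeta,\zeta'])\,\mathrm d^*\zeta=A_f(\zeta')\overline{A_k(\zeta')} .
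\end{equation}
We shall also use the Gaussian integral
\begin{equation}\label{3eq: Gauss}
\int\exp(-|\zeta'|^2/\sigma^2)\e(T[\zeta,\zeta'])\,\mathrm d^*\zeta'=(T\sigma^2/2)^2\exp(-T^2\sigma^2|\zeta|^2/4).
\end{equation}

First let $\sigma\leqslant T^{-1/2}$. Take $k=\theta_T$, for which $A_k(\zeta')=\exp(-T|\zeta'|^2/4)$. The left side of \eqref{3eq: Fourier} is then the Fourier transform $\widehat\mu_f(\zeta')$, and
\[
|A_f(\zeta')|^2\exp(-|\zeta'|^2/\sigma^2)\leqslant|\widehat\mu_f(\zeta')|^2\exp(-|\zeta'|^2/2\sigma^2).
\]
By \eqref{3eq: Gauss},
\begin{equation}\label{3eq: small}
\begin{split}
E_f(\sigma)&\leqslant(T\sigma^2)^2\iint\exp(-T^2\sigma^2|\zeta_1-\zeta_2|^2/2)\dd\mu_f(\zeta_1)\dd\mu_f(\zeta_2)\\
&\ll(T\sigma^2)^2\,m_f(1/T\sigma).
\end{split}
\end{equation}
By \eqref{1eq: mass}, this is $O\big(T^{-2}+\kappa(T\sigma^2)^{7/8}\sigma^{9/8}\big)$, which is acceptable as $T\sigma^2\leqslant1$.

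Next let $\sigma\geqslant2T^{-1/2}$. For $k=f$, the formula \eqref{3eq: Fourier} is Siebert's classical identity: $|A_f|^2$ is its own Fourier transform. Hence \eqref{3eq: Gauss} and \eqref{3eq: small} give
\[
E_f(\sigma)=(T\sigma^2/2)^2E_f(2/T\sigma)\ll m_f(\sigma/2),
\]
which is acceptable as well. The remaining $\sigma$ are covered by the monotonicity of $E_f$.
\end{proof}

\section{Proof of Proposition \ref{prop: bilinear}}

\subsection{Van der Corput's Inequality}

Let $1\leqslant\varDelta\leqslant U$, and let $\nu$ be the uniform probability density on the disc $|s|\leqslant1/2\varDelta$. Let $H_q(p)$ be the integrand in \eqref{1eq: B}. Since $H_q*\nu$ is supported in a fixed disc and has integral $\mathscr B(q)$,
\[
|\mathscr B(q)|^2\ll\|H_q*\nu\|_2^2=\int(\nu*\nu)(s)\int H_q(x+s/2)\overline{H_q(x-s/2)}\dd x\dd s .
\]
Write $f^{(s)}(x)=f(x+s/2)\overline{f(x-s/2)}$ and $b_s(x,q)=b(x+s/2,q)\,b(x-s/2,q)$. After integrating over $q$, we obtain
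\begin{equation}\label{4eq: vdC}
\|\mathscr B\|_2^2\ll\varDelta^2\int_{|s|\leqslant1/\varDelta}\big|I_s\big(f_1^{(s)},f_2^{(-s)};b_s\big)\big|\dd s ,
\end{equation}
where
\[
I_s(F_1,F_2;a)=\iint F_1(x)F_2(-x-\delta q)\,a(x,q)\,\e\big(-Ts\Psi_0(x)-Us\Psi_1(x,q)\big)\dd x\dd q ,
\]
\[
\Psi_0(x)=\int_{-1/2}^{1/2}\Phi_0'(x+rs)\dd r,\qquad \Psi_1(x,q)=\int_{-1/2}^{1/2}\partial_p\Phi_1(x+rs,q)\dd r .
\]
The functions $\Psi_0,\Psi_1$ are defined on the convex set $\mathcal D_s=\{(x,q):(x\pm s/2,q)\in\mathcal D\}$, and their derivatives are bounded there. Call an amplitude $a$ \emph{admissible} if it is supported in $\mathcal D_s$ and it and each of its derivatives are $O(1)$. The amplitude $b_s$ is admissible.

\subsection{Application of H\"ormander's Theorem}

\begin{lem}\label{lem: Hormander}
For admissible $a$, we have
\[
I_s(F_1,F_2;a)\ll(1+U|s|)^{-1}\|F_1\|_2\|F_2\|_2 .
\]
\end{lem}

\begin{proof}
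Absorb $\e(-Ts\Psi_0(x))$ into $F_1$. By a smooth partition of unity, restrict $x$ to a disc $|x-x_0|\leqslant\delta$ with $x_0\in\delta\mathbb Z[i]$. Put
\[
x=x_0+\delta y_1,\qquad q=-y_1-y_2,\qquad\text{so that}\quad-x-\delta q=-x_0+\delta y_2 .
\]
Then $\mathrm dx\dd q=\delta^2\dd y_1\dd y_2$, and $y_1,y_2$ are bounded. As $\delta\ll1$, the new amplitude and the function $\Psi(y_1,y_2)=\Psi_1(x_0+\delta y_1,-y_1-y_2)$ have bounded derivatives. Moreover,
\[
\partial_{y_1}\partial_{y_2}\Psi=\partial_q(\partial_q-\delta\partial_x)\Psi_1
\]
lies within $|c|/2$ of $c$, by \eqref{1eq: nondegenerate}. Since the domain is convex,
\[
|\partial_{y_1}\Psi(y_1,y_2)-\partial_{y_1}\Psi(y_1,y_2')|\geqslant|c||y_2-y_2'|/2 .
\]
By H\"ormander's theorem \cite{Hormander}, an oscillatory integral operator on $L^2(\mathbb R^2)$ with such a phase and with frequency $\lambda$ has norm $O((1+\lambda)^{-1})$. Here $\lambda=U|s|$. The factor $\delta^2$ cancels against the rescaling of the two $L^2$-norms, so our piece is
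\[
\ll(1+U|s|)^{-1}\|F_1\|_{L^2(|x-x_0|\leqslant\delta)}\|F_2\|_{L^2(|x+x_0|\ll\delta)} .
\]
These discs have bounded overlap, and we sum over $x_0$ by Cauchy--Schwarz.
\end{proof}

\subsection{Localization of Frequencies}

Let $\sigma\geqslant1/U$ and $|s|\leqslant\sigma$. Let $\nabla^2$ be the Euclidean Laplacian on $\C$, and put
\[
\Lambda_\sigma=\big(1-(T\sigma)^{-2}\nabla^2\big)^2 .
\]
For $F_1,F_2\in\mathcal S$, write $F_k=\Lambda_\sigma(\Lambda_\sigma^{-1}F_k)$, and integrate by parts in the variables $x$ and $x'=-x-\delta q$. In the coordinates $(x,q)$, a real derivative in $x$ or $x'$, divided by $T\sigma$, is a bounded combination of components of
\[
(T\sigma)^{-1}\nabla_x\qquad\text{and}\qquad(U\sigma)^{-1}\nabla_q .
\]
Each of these sends $a\cdot\e(-Ts\Psi_0-Us\Psi_1)$, with $a$ admissible, to a function of the same form. Indeed $T\sigma\gg U\sigma\geqslant1$, $|s|\leqslant\sigma$, and $\Psi_0$ does not depend on $q$. Hence Lemma \ref{lem: Hormander} gives
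\begin{equation}\label{4eq: localized}
I_s(F_1,F_2;b_s)\ll(1+U|s|)^{-1}\big\|\Lambda_\sigma^{-1}F_1\big\|_2\big\|\Lambda_\sigma^{-1}F_2\big\|_2 .
\end{equation}

Note that $A_f(s,w)=\int f^{(s)}(x)\e(-Twx)\dd x$. Thus, for $f=f_1$ or $f_2$, Plancherel's formula and Lemma \ref{lem: energy} yield
\begin{equation}\label{4eq: energy}
\begin{split}
\int_{|s|\leqslant\sigma}\big\|\Lambda_\sigma^{-1}f^{(s)}\big\|_2^2\dd s&=\int_{|s|\leqslant\sigma}\frac{|A_f(s,w)|^2}{(1+|w|^2/\sigma^2)^4}\,\mathrm d^*(s,w)\\
&\ll\sum_{k\geqslant0}2^{-8k}E_f(2^k\sigma)\ll T^{-2}+\sigma^4+\kappa\sigma^{9/8}.
\end{split}
\end{equation}

\subsection{Conclusion}

Split the integral in \eqref{4eq: vdC} into the disc $|s|\leqslant\sigma=1/U$ and the annuli $\sigma/2<|s|\leqslant\sigma$, where $\sigma=2^k/U\leqslant2/\varDelta$ and $k\geqslant1$. On each part, $1+U|s|\asymp U\sigma$. By \eqref{4eq: localized}, Cauchy--Schwarz, and \eqref{4eq: energy},
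\[
\|\mathscr B\|_2^2\ll\frac{\varDelta^2}U\sum_\sigma\Big(\frac1{T^2\sigma}+\sigma^3+\kappa\sigma^{1/8}\Big)\ll\frac{\varDelta^2}U\Big(\frac U{T^2}+\frac1{\varDelta^3}+\kappa\Big).
\]
Since $U/T^2\ll1/U\leqslant\kappa$, the choice $\varDelta=\kappa^{-1/3}$ proves Proposition \ref{prop: bilinear}.

\section{Mass of Hecke Eigenfunctions in Tubes}

Fix a left-invariant Riemannian distance on $G$ and a compact subset $S_0\subset S$. For $0<\sigma\ll1$, define the tube
\[
\mathcal U_\sigma=\{gh:\mathrm{dist}(g,1)\leqslant\sigma,\ h\in S_0\}.
\]
Its volume is $O(\sigma^4)$.

\subsection{Counting}

Let $\mathfrak s\subset\mathrm M_2(\C)$ be the two-dimensional algebra spanned by $S$. Let $g_0$ lie in a fixed compact subset of $G$. For $Y\geqslant1$, let $\mathcal M(Y,\sigma)$ be the set of $\gamma\in\mathcal O$ such that $\gamma$ is $O(1)$ at the real places, while $g_0^{-1}\gamma g_0$ has norm $O(Y)$ and lies within $O(\sigma Y)$ of $\mathfrak s$.

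\begin{lem}\label{lem: counting}
The set $\mathcal M(Y,\sigma)$ has $O\big(Y^4(1+\sigma Y)^4\big)$ elements. The number of those whose determinant is a square in $\mathfrak o$ is $O\big(Y^{2+\varepsilon}(1+\sigma Y)^4\big)$.
\end{lem}

\begin{proof}
As $\mathcal O$ is a lattice in $\mathrm D\otimes_{\mathbb Q}\mathbb R$, a unit ball in $\mathrm M_2(\C)$ contains $g_0^{-1}\gamma g_0$ for only $O(1)$ of these $\gamma$. Since $\mathfrak s$ has real dimension $4$ and real codimension $4$, the first bound follows by covering with unit balls.

For the second bound, write $\det\gamma=m^2$ and $\gamma_0=2\gamma-\tr\gamma\in\mathcal O$. The traceless matrix $g_0^{-1}\gamma_0g_0$ has norm $O(Y)$ and lies within $O(\sigma Y)$ of the traceless part of $\mathfrak s$, which is a complex line. So there are $O(Y^2(1+\sigma Y)^4)$ choices of $\gamma_0$. We have
\[
(2m-\tr\gamma)(2m+\tr\gamma)=\det\gamma_0 .
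\]
If $\gamma_0\neq0$, then $\det\gamma_0\neq0$, because $\mathrm D$ is a division algebra. The ideal $(\det\gamma_0)$ has $O(Y^\varepsilon)$ divisors. By the unit theorem, each of them has $O(Y^\varepsilon)$ generators whose conjugates are all $O(Y)$. Hence $\gamma_0$ leaves $O(Y^\varepsilon)$ choices for $\tr\gamma$, and so for $\gamma$. If $\gamma_0=0$, then $\gamma\in\mathfrak o$, and there are $O(Y^2)$ such elements.
\end{proof}

\subsection{Amplification}

Bounds for the mass of tubes go back to Bourgain and Lindenstrauss \cite{BL}; see also \cite{SV2,Marshall2,Hou}. We use the amplifier of Iwaniec and Sarnak \cite{IS}. The separate count of square determinants is familiar from the sup-norm problem \cite{HT}.

\begin{lem}\label{lem: tube}
For every Hecke eigenfunction $\Psi\in L^2(X)$ and every $g_0\in G$,
\[
\int_{\mathcal U_\sigma}|\Psi(g_0g)|^2\dd g\ll\sigma^{4/3-\varepsilon}\|\Psi\|_2^2 .
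\]
The implied constant is independent of $\Psi$ and $g_0$.
\end{lem}

\begin{proof}
As $X$ is compact, we may take $g_0$ in a fixed compact set. Define the operator $R:L^2(X)\to L^2(\mathcal U_\sigma)$ by $R\Psi(g)=\Psi(g_0g)$. Then $\|R\|\ll1$, so we may assume that $\sigma$ is small. Put $P=\sigma^{-4/3}$.

By the prime ideal theorem for ray classes, there are $\gg P/\log P$ prime ideals of norm in $(P,2P]$ with a generator $\varpi\equiv1\ (\mathrm{mod}\,\mathfrak q)$ that is positive at the real places. Choose one such generator for each ideal. By the unit theorem, we may arrange that $\varpi\asymp1$ at each real place, so that $|\varpi|\asymp\sqrt P$ in $\C$.

Let $\lambda(n)$ be the eigenvalue of $\RT_n$ on $\Psi$. By \eqref{2eq: Hecke}, there is $k\in\{1,2\}$ such that $|\lambda(\varpi^k)|\geqslant1/2$ for at least half of these $\varpi$. Sum over this half to form
\[
\mathcal A=\sum_\varpi\operatorname{sgn}\lambda(\varpi^k)\,\RT_{\varpi^k}.
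\]
Then $\mathcal A\Psi=L\Psi$ with $L\gg P/\log P$, and by \eqref{2eq: Hecke},
\begin{equation}\label{5eq: amplified}
L^2\|R\Psi\|_2^2\leqslant\|R\mathcal A^2R^*\|\,\|\Psi\|_2^2\ll(P+\Sigma_1+\Sigma_2)\|\Psi\|_2^2 ,
\end{equation}
where
\[
\Sigma_l=\sum_{\varpi,\varpi'}\big\|R\,\RT_{(\varpi\varpi')^l}R^*\big\| ,
\]
the terms $\varpi=\varpi'$ being included.

By unfolding, $\sqrt{\RN(n)}\,R\,\RT_nR^*$ is a sum of left translations by $g_0^{-1}\gamma g_0$, $\gamma\in\mathcal O(n)$, each cut down to $\mathcal U_\sigma$. Every term has norm at most $1$ and vanishes unless $g_0^{-1}\gamma g_0\in\mathcal U_\sigma\mathcal U_\sigma^{-1}$. In that case, the matrix $g_0^{-1}\gamma g_0/\sqrt n$ is bounded and lies within $O(\sigma)$ of $\mathfrak s$.

For $n=(\varpi\varpi')^l$, put $Y=P^{l/2}$, so that $|n|\asymp\sqrt{\RN(n)}\asymp Y^2$. Since $\mathrm D$ is definite at the real places, such a $\gamma$ belongs to $\mathcal M(Y,\sigma)$. The two bounds in Lemma \ref{lem: counting} now give
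\[
\Sigma_1\ll P(1+\sigma\sqrt P)^4\ll P,\qquad \Sigma_2\ll P^\varepsilon(1+\sigma P)^4\ll P^{1+\varepsilon}.
\]
The lemma follows from \eqref{5eq: amplified}.
\end{proof}

\subsection{Equidistribution}

We need AQUE on the frame bundle $X$, which is where Shem-Tov and Silberman prove it. See \cite[Theorem 2 and \S3]{STS}, and steps (2)--(4) of the outline in \cite[\S1.3]{STS}.

\begin{lem}[Shem-Tov--Silberman]\label{lem: STS}
Let $\Psi_n\in L^2(X)$ be Hecke eigenfunctions of norm one. If $|\Psi_n|^2\dd x$ converges weakly to a measure invariant under the diagonal torus of $G$, then this measure is $\mathrm dx$.
\end{lem}

The same holds for the conjugate torus $S$, because right translations preserve Hecke eigenfunctions. The next lemma is a version of the microlocal lift; compare \cite{SV1,NV}.

\begin{lem}\label{lem: lift}
Fix $B\in L^2(\C)$ of norm one. For Hecke--Maass forms $\phi$ with $t\to\infty$, the measures $|\phi_B|^2\dd x$ converge weakly to $\mathrm dx$.
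\end{lem}

\begin{proof}
By separability, every sequence of forms has a subsequence along which
\[
Q_\Theta(B_1,B_2)=\lim\int_X\Theta\,\phi_{B_1}\overline{\phi_{B_2}}
\]
exists for all $\Theta\in C(X)$ and $B_1,B_2\in L^2(\C)$. Each $Q_\Theta$ is a bounded sesquilinear form.

Fix $Z_0\in\C$, and let $h(z)=z+Z_0/\sqrt t$ or $h(z)=(1+Z_0/\sqrt t)z$. Up to a unimodular factor independent of $B_1$, and an error $o(1)$ in $L^2$, the vector $\pi_t(h^{-1})B_1^{[t]}$ is the wave packet attached to
\[
B_1(Z+Z_0)\qquad\text{or}\qquad\e(Z_0Z)B_1(Z),
\]
respectively. Since $h\to1$ and $\Theta$ is uniformly continuous, $Q_\Theta$ is invariant under translations and modulations. These act irreducibly on $L^2(\C)$, so
\[
Q_\Theta(B_1,B_2)=\mu(\Theta)\langle B_1,B_2\rangle
\]
for a probability measure $\mu$. Thus $|\phi_{B_1}|^2\dd x\to\mu$ for every unit vector $B_1$.

Now take a unit vector $B_1\in C_c^\infty(\C)$ and $h\in S$. By \eqref{2eq: torus} and Lemma \ref{lem: torus} (1), there is a fixed unit vector $B_2$ such that $|\phi_{B_1}(xh^{-1})|^2-|\phi_{B_2}(x)|^2\to0$ in $L^1(X)$. Hence $\mu$ is $S$-invariant, and $\mu=\mathrm dx$ by Lemma \ref{lem: STS}.
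\end{proof}

\subsection{Bounds for the Husimi Measure}

Write $\e_\xi(z)=\e(\xi z)$.

\begin{lem}\label{lem: Husimi}
Fix $u\in C_c^\infty(\C)$ and $\chi\in C_c^\infty(\C^\times)$. Let $\phi$ be a Hecke--Maass form with $t\asymp T$. For $g\in G$, put
\[
f_g(p)=\chi(p)\,\iota(u\,\e_{Tp})(g).
\]
For each $0<\kappa\leqslant1$ there is $T_0(\kappa)$ such that, if $T\geqslant T_0(\kappa)$, then $f_g$ satisfies \eqref{1eq: mass}. The implied constants are independent of $\kappa$, $\phi$, and $g$.
\end{lem}

\begin{proof}
In $\langle f_g,\rho(p,w)\theta_T\rangle$, move the integral inside $\iota$ and substitute $x=p+y/\sqrt T$. This gives
\begin{equation}\label{5eq: density}
\mathrm d\mu_{f_g}(p,w)=(2\pi)^{-2}|\iota(v_{p,w})(g)|^2\dd p\dd w ,
\end{equation}
where
\begin{align*}
v_{p,w}(z)&=\sqrt T\,u(z)\,C_p\big(\sqrt T(z-w)\big)\,\e\big(Tp(z-w)\big),\\
C_p(Z)&=\int_\C\chi(p+y/\sqrt T)\,\theta_1(y)\,\e(yZ)\dd y .
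\end{align*}
Every Schwartz seminorm of $C_p$ is $O_N\big((1+\sqrt T\,\mathrm{dist}(p,\operatorname{supp}\chi))^{-N}\big)$ for any $N$.

Fix a compact neighborhood $\Omega\subset\C^\times\times\C$ of $\operatorname{supp}\chi\times\operatorname{supp}u$. For $\zeta=(p,w)\notin\Omega$, we have $\|v_\zeta\|_{C^4}\ll_N(T(1+|\zeta|))^{-N}$. The Sobolev inequality on $X$ gives $\|\iota(v)\|_\infty\ll T^4\|v\|_{C^4}$ for smooth $v$ supported in $\operatorname{supp}u$. So the density in \eqref{5eq: density} is $O((1+|\zeta|)^{-5})$ outside $\Omega$, and this part of the measure satisfies \eqref{1eq: mass}.

For $\zeta\in\Omega$, define $h_\zeta\in G$ by $h_\zeta(z)=w+tz/Tp$. Then $\pi_t(h_\zeta^{-1})v_\zeta=B^{[t]}$, where $B(Z)$ is a bounded multiple of
\[
u\big(h_\zeta(Z/\sqrt t)\big)\,C_p\big(\sqrt{t/T}\,Z/p\big).
\]
These $B$ form a bounded subset of $\mathcal S$, and the $B^{[t]}$ are supported in a fixed disc. Let $S_0$ be given by Lemma \ref{lem: torus} (2). By \eqref{2eq: torus},
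\[
|\iota(v_\zeta)(g)|=|\phi_{B_h}(gh_\zeta h)|,\qquad(h\in S_0),
\]
with $B_h$ in a bounded subset of $\mathcal S$.

Let $H_1,H_2,\dots$ be the Hermite basis of $L^2(\C)$, ordered by degree. The Hermite expansion of $B_h$ converges in $\mathcal S$, and its coefficients decay rapidly, uniformly in $\zeta$, $h$, and $T$. By Cauchy--Schwarz,
\begin{equation}\label{5eq: majorant}
|\iota(v_\zeta)(g)|^2\ll\Xi(gh_\zeta h),\qquad \Xi=\sum_{k\geqslant1}k^{-2}|\phi_{H_k}|^2 .
\end{equation}
The $h_\zeta$, for $\zeta\in\C^\times\times\C$, run over the stabilizer of $\infty$, which meets $S$ trivially. So $(\zeta,h)\mapsto h_\zeta h$ is a diffeomorphism onto an open subset of $G$, with Jacobian $\asymp1$ on $\Omega\times S_0$.

Integrating \eqref{5eq: majorant} over $\Omega\times S_0$, we get $\mu_{f_g}(\Omega)\ll\int_X\Xi\ll1$, and hence $\|f_g\|_2\ll1$. In the same way, if $\mathcal K$ is a ball of radius $\sigma\leqslant1$, then
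\begin{equation}\label{5eq: ball}
\mu_{f_g}(\mathcal K\cap\Omega)\ll\sup_{g_0\in G}\int_{\mathcal U_{C\sigma}}\Xi(g_0x)\dd x
\end{equation}
for a constant $C$.

Put $\sigma_0=\kappa^8$. For $\sigma\leqslant\sigma_0$, apply Lemma \ref{lem: tube} to each $\phi_{H_k}$. The right side of \eqref{5eq: ball} is then $\ll\sigma^{5/4}\leqslant\kappa\sigma^{9/8}$.

For $\sigma=\sigma_0$, majorize the characteristic function of $\mathcal U_{C\sigma_0}$ by a function in $C_c(G)$ of integral $O(\sigma_0^4)$. The $\varGamma$-periodizations of its left translates form a compact subset of $C(X)$, and weak convergence of bounded measures is uniform on such a set. By Lemma \ref{lem: lift}, $\Xi\dd x$ converges weakly to $(\pi^2/6)\dd x$. So the right side of \eqref{5eq: ball} is $O(\sigma_0^4)$ once $T\geqslant T_0(\kappa)$.

Finally, a ball of radius $\sigma>\sigma_0$ is covered by $O((\sigma/\sigma_0)^4)$ balls of radius $\sigma_0$, so its measure is $O(\sigma^4)$.
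\end{proof}

\section{Formulae for the Invariant Trilinear Form}

\subsection{Spherical Vectors}

For smooth vectors $v_k$ of $\pi_{t_k}$, $k=1,2,3$, define
\begin{multline*}
\ell(v_1,v_2,v_3)=\iiint v_1(w_1)v_2(w_2)v_3(w_3)\,|w_1-w_2|^{-1+i(t_1+t_2-t_3)}\\
\cdot|w_1-w_3|^{-1+i(t_1+t_3-t_2)}|w_2-w_3|^{-1+i(t_2+t_3-t_1)}\dd w_1\dd w_2\dd w_3 .
\end{multline*}
The integral converges absolutely. It is $G$-invariant, since
\[
|h(w)-h(w')|^2=|h'(w)h'(w')|\,|w-w'|^2 .
\]

\begin{lem}\label{lem: trilinear}
Every continuous $G$-invariant trilinear form on the smooth vectors of $\pi_{t_1}$, $\pi_{t_2}$, $\pi_{t_3}$ is a multiple of $\ell$. If $t_1,t_2,t_3\geqslant1$ satisfy the triangle inequalities, then
\begin{equation}\label{6eq: spherical}
\big|\ell\big(v_{t_1}^\circ,v_{t_2}^\circ,v_{t_3}^\circ\big)\big|^2\asymp\frac1{t_1t_2t_3}.
\end{equation}
\end{lem}

\begin{proof}
The first assertion is the multiplicity one theorem for $\mathrm{GL}_2(\C)$; see Loke \cite{Loke}. By stereographic projection, the spherical value is a Bernstein--Reznikov integral over three copies of the 2-sphere. Its evaluation in \cite{CKOP} shows that its modulus is an absolute constant times that of
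\[
\Gamma\Big(\frac{1+i(t_1+t_2+t_3)}2\Big)\prod_{k=1}^3\frac{\Gamma\big((1+i(t_1+t_2+t_3-2t_k))/2\big)}{\Gamma(1+it_k)} .
\]
Now use $|\Gamma(1/2+iy)|^2=\pi/\cosh\pi y$ and $|\Gamma(1+iy)|^2=\pi y/\sinh\pi y$. The exponential factors cancel by the triangle inequalities.
\end{proof}

\subsection{Test Vectors}

Under the conditions \eqref{1eq: triangle}, set
\begin{equation}\label{6eq: parameters}
T=t_1+t_2-U,\qquad\delta=\frac UT,\qquad\alpha=1+\frac{t_1-t_2}U,\qquad\beta=2-\alpha .
\end{equation}
Then $(\alpha,\delta)$ lies in the compact set $[\eta,2-\eta]\times[0,1/\eta]$. Moreover, $t_1=(T+\alpha U)/2$ and $t_2=(T+\beta U)/2$ are both $\asymp T$. For $u_1,u_2,u_3\in C_c^\infty(\C)$, define
\[
L(p,q;t_3)=\ell\big(u_1\e_{Tp},\,u_2\e_{-Tp-Uq},\,u_3\e_{Uq}\big).
\]

\begin{lem}\label{lem: test}
Fix $(\alpha_0,\delta_0)\in(0,2)\times[0,\infty)$. There are $u_1,u_2,u_3$, a bidisc $\mathcal D$, and a real $b\in C_c^\infty(\mathcal D)$ such that the following holds for $(\alpha,\delta)$ near $(\alpha_0,\delta_0)$ and $U$ large.

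{\rm(1)} For $(p,q)\in\mathcal D$, both $p$ and $-p-\delta q$ lie in a fixed compact subset of $\C^\times$.

{\rm(2)} There are $\Phi_0,\Phi_1$, depending only on $(\alpha,\delta)$ and satisfying the hypotheses of Proposition \ref{prop: bilinear} uniformly, such that for all $t_3\in[U,U+1]$,
\begin{equation}\label{6eq: lower}
\bigg|\iint b(p,q)\,\e\big(-T\Phi_0(p)-U\Phi_1(p,q)\big)L(p,q;t_3)\dd p\dd q\bigg|\gg\frac1{TU}.
\end{equation}
\end{lem}

\begin{proof}
Let $u_1,u_2,u_3\geqslant0$ be supported in small discs about $2$, $0$, $1$ respectively, and positive at these points. Write $t_3=U+\tau$, $z=w_1-w_2$, and $y=w_3-w_2$. Then
\begin{multline*}
L(p,q;t_3)=\iint a_\tau(z,y)\,\e\big(T(\log z+pz)\big)\\
\cdot\e\big(U(\alpha\log(z-y)+\beta\log y+qy)\big)\dd y\dd z ,
\end{multline*}
where
\[
a_\tau(z,y)=|z|^{-1-i\tau}|y(z-y)|^{-1+i\tau}\int u_1(w+z)u_2(w)u_3(w+y)\dd w .
\]
This amplitude is supported near $(2,1)$ and does not vanish at that point. The critical points of the phase are given by
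\begin{equation}\label{6eq: critical}
p=-\frac1z-\frac{\delta\alpha}{z-y},\qquad q=\frac\alpha{z-y}-\frac\beta y .
\end{equation}
With $\beta_0=2-\alpha_0$, we center $\mathcal D$ at
\[
p_0=-1/2-\delta_0\alpha_0,\qquad q_0=\alpha_0-\beta_0 ,
\]
which corresponds to $(z,y)=(2,1)$. We call this, with $(\alpha,\delta)=(\alpha_0,\delta_0)$, the base point. Since $p_0<0$ and $-p_0-\delta_0q_0=1/2+\delta_0\beta_0>0$, (1) holds if $\mathcal D$ is small.

Put $k_1=\alpha/(z-y)^2$, $k_2=\beta/y^2$, and $k_3=1/z^2$. Differentiating \eqref{6eq: critical}, we find
\begin{equation}\label{6eq: differential}
\mathrm dp=(k_3+\delta k_1)\dd z-\delta k_1\dd y,\qquad\mathrm dq=-k_1\dd z+(k_1+k_2)\dd y .
\end{equation}
The determinant $J=k_3(k_1+k_2)+\delta k_1k_2$ is positive at the base point. Hence \eqref{6eq: critical} defines $z$ and $y$ as holomorphic functions of $(p,q,\alpha,\delta)$ near that point.

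Apply stationary phase with parameters \cite[\S1.1]{Sogge}, first in $y$ with frequency $U$, and then in $z$ with frequency $T$. The first application gives $U^{-1}$ times the oscillatory factor at the critical point, times an amplitude whose $z$-derivatives are bounded uniformly in $U$. In the second, $\delta$ is a smooth bounded parameter of the phase. The complex second derivatives of the two phases at their critical points are $-(k_1+k_2)$ and $-J/(k_1+k_2)$, and both are non-zero. If the supports and $\mathcal D$ are small, we obtain
\begin{equation}\label{6eq: asymptotic}
L(p,q;t_3)=\frac{\e(T\Phi(p,q))}{TU}\bigg(\frac{4\pi^2a_\tau(z,y)}{|J|}+O\Big(\frac1U\Big)\bigg),
\end{equation}
where $(z,y)$ solves \eqref{6eq: critical} and
\[
\Phi(p,q)=\log z+pz+\delta\big(\alpha\log(z-y)+\beta\log y+qy\big).
\]
As $\partial_q\Phi=\delta y$, we have $T\Phi=T\Phi_0+U\Phi_1$, with
\[
\Phi_0(p)=\Phi(p,q_0),\qquad\Phi_1(p,q)=\int_{q_0}^qy(p,q')\dd q'
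\]
(a complex line integral). The main term in the brackets in \eqref{6eq: asymptotic} is continuous, and it is non-zero at the base point for every $\tau\in[0,1]$. So \eqref{6eq: lower} holds for any non-zero $b\geqslant0$, provided that $\mathcal D$ and the neighborhood of $(\alpha_0,\delta_0)$ are small.

It remains to check \eqref{1eq: nondegenerate}. By \eqref{6eq: differential}, $\partial_py=k_1/J$ and $\partial_qy=(k_3+\delta k_1)/J$. With $x_1=1/(z-y)$ and $x_2=1/y$, it follows that
\[
\partial_q(\partial_q-\delta\partial_p)\Phi_1=(\partial_q-\delta\partial_p)y=\frac{k_3}J=\frac1{\alpha x_1^2+\beta x_2^2+\delta\alpha\beta(x_1+x_2)^2}.
\]
Since $q=\alpha x_1-\beta x_2$, we have $\alpha\,\partial_px_1=\beta\,\partial_px_2=-k_1k_2/J$. At the base point this is negative, and $x_1=x_2=1$. Therefore $\partial_p\partial_q(\partial_q-\delta\partial_p)\Phi_1$ takes a value $c>0$ there. Shrinking the neighborhoods once more, before choosing $b$, gives \eqref{1eq: nondegenerate} and the bounds for the derivatives.
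\end{proof}

\section{Proof of Theorem \ref{thm: window}}

Keep the notation \eqref{6eq: parameters}. By compactness, we may assume that $(\alpha,\delta)$ lies in one of the neighborhoods given by Lemma \ref{lem: test}. Let $U$ be large, and let $j$ run over the indices with $U\leqslant t_j\leqslant U+1$. Write $\iota_1,\iota_2$ for the isometries attached to $\phi_1,\phi_2$, and $\iota_{\psi_j}$ for the one attached to $\psi_j$.

\subsection{Change of Test Vectors}

We combine multiplicity one with Bessel's inequality, following Bernstein and Reznikov \cite{BR}. By Lemma \ref{lem: trilinear}, there are constants $c_j$ such that
\begin{equation}\label{7eq: proportional}
\int_X\iota_1(v_1)\,\iota_2(v_2)\,\iota_{\psi_j}(v_3)=c_j\,\ell(v_1,v_2,v_3)
\end{equation}
for all smooth vectors, where $\ell$ is formed with third parameter $t_j$. Taking the spherical vectors and using \eqref{6eq: spherical}, we get
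\begin{equation}\label{7eq: spherical}
\|\Pi_U(\phi_1\phi_2)\|_2^2\ll\frac1{T^2U}\sum_j|c_j|^2 .
\end{equation}

Choose $\chi\in C_c^\infty(\C^\times)$ equal to $1$ on the compact set in Lemma \ref{lem: test} (1). For $g\in X$, let $\mathscr B_g(q)$ be the integral \eqref{1eq: B} formed with
\[
f_1(p)=\chi(p)\,\iota_1(u_1\e_{Tp})(g),\qquad f_2(p)=\chi(p)\,\iota_2(u_2\e_{Tp})(g).
\]
In \eqref{7eq: proportional}, take the three vectors that define $L(p,q;t_j)$, and integrate against $b\cdot\e(-T\Phi_0-U\Phi_1)$. By \eqref{6eq: lower},
\[
\frac{|c_j|}{TU}\ll\bigg|\int_\C\int_X\mathscr B_g(q)\,\iota_{\psi_j}(u_3\e_{Uq})(g)\dd g\dd q\bigg| .
\]
The variable $q$ is confined to a fixed disc, and $\mathscr B_g(q)$ does not depend on $j$. For each $q$, the functions $\iota_{\psi_j}(u_3\e_{Uq})$ are orthogonal in $L^2(X)$, and each has norm $\|u_3\|_2$. By Cauchy--Schwarz in $q$ and Bessel's inequality in $j$,
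\[
\sum_j|c_j|^2\ll(TU)^2\int_X\int_\C|\mathscr B_g(q)|^2\dd q\dd g .
\]
Together with \eqref{7eq: spherical}, this gives
\begin{equation}\label{7eq: reduction}
\|\Pi_U(\phi_1\phi_2)\|_2^2\ll U\sup_{g\in X}\|\mathscr B_g\|_2^2 .
\end{equation}

\subsection{Application of Proposition \ref{prop: bilinear}}

Let $0<\kappa\leqslant1$. Since $T\geqslant\eta U$, we have $U\geqslant1/\kappa$ and $T\geqslant T_0(\kappa)$ once $U$ is large in terms of $\kappa$. By Lemma \ref{lem: Husimi}, the functions $f_1$ and $f_2$ then satisfy \eqref{1eq: mass}, uniformly in $g$. Proposition \ref{prop: bilinear} and \eqref{7eq: reduction} yield
\[
\|\Pi_U(\phi_1\phi_2)\|_2^2\ll\kappa^{1/3}.
\]
The implied constant does not depend on $\kappa$, $\phi_1$, or $\phi_2$. Since $\kappa$ is arbitrary, Theorem \ref{thm: window} follows.

\section{Proof of Theorems \ref{thm: QUE} and \ref{thm: cubic}}

Let $\kappa>0$. If $U\leqslant(2-\eta)t$, then \eqref{1eq: triangle} holds for $\phi_1=\phi_2=\phi$, with $\eta/2$ in place of $\eta$. By Theorem \ref{thm: window}, there is $U_0\geqslant1$, independent of $\phi$, such that
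\[
\|\Pi_U(\phi^2-1)\|_2=\|\Pi_U(\phi^2)\|_2\leqslant\kappa,\qquad(U_0\leqslant U\leqslant(2-\eta)t).
\]
For $U\leqslant U_0$, we have
\[
\|\Pi_U(\phi^2-1)\|_2^2\leqslant\sum_{t_j\leqslant U_0+1}\bigg|\int_M(\phi^2-1)\psi_j\bigg|^2 .
\]
The sum is finite, and each term tends to zero, because $\phi^2$ converges weakly to $1$ by \cite[Theorem 1]{STS}. This proves Theorem \ref{thm: QUE}.

Finally, $\Pi_t\phi=\phi$ and $\int_M\phi=0$, so
\[
\bigg|\int_M\phi^3\bigg|=\big|\langle\Pi_t(\phi^2-1),\phi\rangle\big|\leqslant\|\Pi_t(\phi^2-1)\|_2 ,
\]
and Theorem \ref{thm: cubic} follows from Theorem \ref{thm: QUE}.

\end{document}
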